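\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\norm[1]{\left\lVert#1\right\rVert}
\newcommand\E{\mathbb E}
\newcommand\se{\sqrt{\mathrm e}}

\title{A coarsely universal Banach space of finite cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Banach space of finite cotype into which every separable metric space embeds coarsely and uniformly. More precisely, the $\alpha$-snowflake of $c_0$ admits a bi-Lipschitz embedding into some space of cotype~$q$ if and only if $\alpha\leq1-2/q$. It follows that the sharp metric cotype inequality of Mendel and Naor can fail for every $q>2$, that there are no expanders with respect to all spaces of finite cotype, and that Kalton's conjecture on $\mathcal K$-spaces is false.
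\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces in this paper are real, $(M,d)$ is a metric space with a base point~$o$, and $\varepsilon_1,\varepsilon_2,\ldots$ are independent uniformly distributed signs. A Banach space~$Y$ has cotype $q\in[2,\infty)$ with constant~$C$ if
\begin{equation}\label{eq:cotype}
\left(\sum_{j=1}^n\norm{y_j}^q\right)^{1/q}\leq C\cdot\E\norm{\sum_{j=1}^n\varepsilon_jy_j}
\end{equation}
holds for all $n$ and all $y_1,\ldots,y_n\in Y$. Suppose that a map $f:M\to Y$ satisfies
\begin{equation*}
\rho(d(x,y))\leq\norm{f(x)-f(y)}\leq\omega(d(x,y))
\end{equation*}
with non-decreasing $\rho,\omega:[0,\infty)\to[0,\infty)$. It is a coarse embedding if $\rho$ is unbounded. It is a uniform embedding if $\rho(s)>0$ for $s>0$ and $\omega(s)\to0$ for $s\to0$. We call $Y$ coarsely universal if every separable metric space embeds coarsely into it. Our problem arises from the following result of M.~Mendel and A.~Naor:

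\begin{theorem}[\cite{MN08}]\label{thm:MN}
Assume that $Y$ has non-trivial type and cotype~$q$. If a Banach space embeds coarsely or uniformly into~$Y$, then it has cotype~$r$ for every $r>q$.
\end{theorem}

Since $c_0$ has no finite cotype, such a space $Y$ is not coarsely universal. Neither is any reflexive space, by a theorem of N.~Kalton~\cite{Kalton07}. Under the approximation property, finite cotype of both $Y$ and $Y^*$ has recently been shown to entail non-trivial type~\cite{OpenAI26}, so that it excludes universality as well. Does finite cotype of $Y$ alone suffice? In particular, can the assumption on type be removed from Theorem~\ref{thm:MN}? The question goes back to~\cite{MN08}, and to the best of our knowledge it has remained open. We show that the answer is negative, with a sharp bound on the exponent.

\begin{theorem}\label{thm:snowflake}
For $0<\alpha<1$ and $2\leq q<\infty$, the following are equivalent:
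\begin{enumerate}[label=(\alph*)]
\item We have $\alpha\leq1-2/q$.
\item For every metric space $M$ there are a Banach space $Y$ of cotype~$q$ with constant $\se$ and a map $\iota:M\to Y$ with $\norm{\iota(x)-\iota(y)}=d(x,y)^\alpha$.
\item The space $c_0$ with the metric $\norm{x-y}^\alpha$ admits a bi-Lipschitz embedding into some Banach space of cotype~$q$.
\end{enumerate}
\end{theorem}

If we give up moduli of power type, then one space works for all $q>2$:

\begin{theorem}\label{thm:universal}
There is a separable Banach space $Z$, of cotype~$q$ for every $q>2$, such that each separable metric space admits a map into $Z$ that is both a coarse and a uniform embedding.
\end{theorem}

These theorems bear on three further problems. The first concerns metric cotype. Mendel and Naor~\cite{MN08} proved that $Y$ has cotype~$q$ if and only if there is a $\Gamma>0$ such that each $n$ admits an even~$m$ with
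\begin{equation}\label{eq:metric-cotype}
\sum_{j=1}^n\E\norm{f\left(x+\frac m2e_j\right)-f(x)}^q\leq\Gamma^qm^q\cdot\E\norm{f(x+\sigma)-f(x)}^q
\end{equation}
for all $f:\mathbb Z_m^n\to Y$. Here $x\in\mathbb Z_m^n$ and $\sigma\in\{-1,0,1\}^n$ are independent and uniformly distributed. When $Y$ has non-trivial type, they obtained the optimal order $m=O(n^{1/q})$, and they asked whether it is available for every space of cotype~$q$. The general bound $m=O(n^{1+1/q})$ is due to O.~Giladi, Mendel and Naor~\cite{GMN11}, and the optimal order is known for further classes of spaces (see~\cite{EMN19}). For each $q>2$, we obtain a space of cotype~$q$ in which $m$ must be at least of order $\sqrt n$ (Corollary~\ref{cor:metric-cotype}).

The second problem concerns expanders. Consider finite connected graphs $(V,E)$ of bounded degree with $|V|\to\infty$. They are expanders with respect to $Y$ if
\begin{equation}\label{eq:Poincare}
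\frac1{|V|^2}\sum_{u,v\in V}\norm{\varphi(u)-\varphi(v)}^2\leq\frac{\gamma}{|E|}\sum_{\{u,v\}\in E}\norm{\varphi(u)-\varphi(v)}^2
\end{equation}
holds for all $\varphi:V\to Y$, with $\gamma$ independent of the graph. V.~Lafforgue~\cite{Lafforgue09} found graphs that are expanders with respect to all spaces of non-trivial type. N.~Ozawa~\cite{Ozawa04} showed that classical expanders do not embed coarsely into spaces with an unconditional basis and finite cotype. It has been asked whether some, or even all, classical expanders satisfy~(\ref{eq:Poincare}) in every space of finite cotype (see~\cite{MN14,Pisier10}). We will see that there are no expanders at all with respect to~$Z$ (Corollary~\ref{cor:expanders}).

The third problem concerns almost additive maps. A map $F:X\to\mathbb R$ on a Banach space is quasi-linear with constant~$Q$ if $F(sx)=sF(x)$ for all $s\in\mathbb R$ and
\begin{equation*}
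|F(x+y)-F(x)-F(y)|\leq Q\cdot(\norm x+\norm y).
\end{equation*}
One calls $X$ a $\mathcal K$-space if each such $F$ admits a linear map~$L$, not necessarily continuous, and a number $K$ with $|F(x)-L(x)|\leq K\norm x$ for all~$x$. Spaces of non-trivial type are $\mathcal K$-spaces while $\ell_1$ is not~\cite{Kalton78}, and Kalton and J.~Roberts~\cite{KR83} proved that $c_0$ and $\ell_\infty$ are $\mathcal K$-spaces. Kalton conjectured that $X$ is a $\mathcal K$-space whenever $X^*$ has finite cotype (see~\cite[Section~4]{Kalton03} and~\cite{CC23}). We show that the space of H\"older functions on $c_0$ is a counterexample (Theorem~\ref{thm:K-space}). The converse direction of the same argument shows that every $C^*$-algebra is a $\mathcal K$-space. As far as we know, this was open even for the compact operators on Hilbert space.

Our construction bears some resemblance to the analysis of convex combinations by A.~Freund and U.~Kohlenbach~\cite[Section~2]{FK21}, which follows R.~Bruck~\cite{Bruck81}. There, an estimate for the nonlinearity of a map on pairs of points is extended to combinations of any length. The decisive step~\cite[Lemma~2.6]{FK21}, a form of B.~Maurey's empirical method, replaces a combination by a random one with the same expectation. It then uses that independent centred terms cancel. In our setting, such cancellation occurs for test functions rather than points. If $g_1,\ldots,g_n$ are $1$-Lipschitz and bounded by~$t$, then $\frac1n\sum\varepsilon_jg_j$ is still $1$-Lipschitz, but its typical value at any given point is at most of order $t/\sqrt n$. Thus averaging moves us to a smaller scale at no cost in the Lipschitz constant. A norm that gives more weight to small scales turns this into a cotype inequality.

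One difficulty is that the smaller bound is needed at all points at once. We achieve this with the imaginary Riesz product of R.~Salem and A.~Zygmund~\cite{SZ47}, which is familiar from a classical proof of Khintchine's inequality. The spaces that result are not new. Up to isomorphism, those in Theorem~\ref{thm:snowflake} are the Lipschitz-free spaces over snowflakes. These were studied by Kalton~\cite{Kalton04}, who showed that they have the Schur property and used them for universal embeddings. What we add is the bound on their cotype.

\section{Random signs and Lipschitz functions}\label{sect:signs}

In this section, we prove an inequality that relates norms at different scales. Write $\mathcal V(M)$ for the space of finitely supported $\mu:M\to\mathbb R$ with $\sum_x\mu(x)=0$. It is spanned by the differences $\delta_x-\delta_y$ of point masses. For $g:M\to\mathbb R$ we abbreviate $\mu(g):=\sum_x\mu(x)g(x)$. The following are the usual bounded Lipschitz norms.

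\begin{definition}
For $\mu\in\mathcal V(M)$ and $t>0$ we put
\begin{equation*}
\norm\mu_t:=\sup\{\mu(g)\,|\,g:M\to[-t,t]\text{ is $1$-Lipschitz}\}.
\end{equation*}
\end{definition}

Each $\norm\cdot_t$ is a norm, and $\norm\mu_t$ is non-decreasing in~$t$. We have
\begin{equation}\label{eq:dipole}
\norm{\delta_x-\delta_y}_t=\min\{d(x,y),2t\},
\end{equation}
where the supremum is attained by $g=\min\{d(\cdot,y),2t\}-t$. Hence each $\mu$ admits a constant $C_\mu$ with $\norm\mu_t\leq C_\mu\min\{1,t\}$ for all~$t$.

The next function will serve as a bounded substitute for the sum $\sum\varepsilon_jv_j$.

\begin{definition}
For $\varepsilon\in\{-1,1\}^n$ and $v\in\mathbb R^n$ we set
\begin{equation*}
P_\varepsilon(v):=\operatorname{Im}\prod_{j=1}^n(1+\mathrm i\,\varepsilon_jv_j).
\end{equation*}
\end{definition}

It has the same correlations with the signs as that sum, and nearly the same Lipschitz constant:

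\begin{lemma}\label{lem:Riesz}
For $u,v$ in the Euclidean unit ball of $\mathbb R^n$ we have
\begin{equation*}
\E(\varepsilon_jP_\varepsilon(v))=v_j,\qquad|P_\varepsilon(v)|\leq\se,\qquad|P_\varepsilon(u)-P_\varepsilon(v)|\leq\se\cdot\sum_{j=1}^n|u_j-v_j|.
\end{equation*}
\end{lemma}
\begin{proof}
The first claim follows by independence, since $\E(\varepsilon_j(1+\mathrm i\,\varepsilon_jv_j))=\mathrm i\,v_j$ and $\E(1+\mathrm i\,\varepsilon_kv_k)=1$. For any $I\subseteq\{1,\ldots,n\}$ we have
\begin{equation*}
\left|\prod_{k\in I}(1+\mathrm i\,\varepsilon_kv_k)\right|=\prod_{k\in I}(1+v_k^2)^{1/2}\leq\exp\left(\frac12\sum_{k\in I}v_k^2\right)\leq\se.
\end{equation*}
With $I=\{1,\ldots,n\}$ this is the second claim. If we omit $j$ from $I$, we get the bound $|\partial_jP_\varepsilon|\leq\se$ on the unit ball. The third claim follows by integration along the segment from $v$ to~$u$.
\end{proof}

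We now substitute Lipschitz functions for the numbers~$v_j$.

\begin{proposition}\label{prop:scales}
Consider $\mu_1,\ldots,\mu_n\in\mathcal V(M)$ and $\lambda_1,\ldots,\lambda_n>0$ with $\sum\lambda_j=1$. For every $t>0$ we have
\begin{equation*}
\sum_{j=1}^n\lambda_j\norm{\mu_j}_{t/\sqrt{\lambda_j}}\leq\se\cdot\E\norm{\sum_{j=1}^n\varepsilon_j\mu_j}_t.
\end{equation*}
\end{proposition}
\begin{proof}
Take $1$-Lipschitz functions $g_j:M\to\mathbb R$ with $|g_j|\leq t/\sqrt{\lambda_j}$, and define $v:M\to\mathbb R^n$ by $v_j(x):=\lambda_jg_j(x)/t$. Since $\sum_jv_j(x)^2\leq\sum_j\lambda_j=1$ holds at every point, Lemma~\ref{lem:Riesz} applies to
\begin{equation*}
h_\varepsilon(x):=t\cdot P_\varepsilon(v(x)).
\end{equation*}
It yields $\E(\varepsilon_jh_\varepsilon)=\lambda_jg_j$ and $|h_\varepsilon|\leq\se\cdot t$, as well as
\begin{equation*}
|h_\varepsilon(x)-h_\varepsilon(y)|\leq\se\cdot\sum_{j=1}^n\lambda_j|g_j(x)-g_j(y)|\leq\se\cdot d(x,y).
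\end{equation*}
So $h_\varepsilon/\se$ is admissible in the definition of $\norm\cdot_t$, for every choice of signs. Hence
\begin{equation*}
\sum_{j=1}^n\lambda_j\mu_j(g_j)=\E\left(\sum_{j=1}^n\varepsilon_j\mu_j(h_\varepsilon)\right)\leq\se\cdot\E\norm{\sum_{j=1}^n\varepsilon_j\mu_j}_t.
\end{equation*}
It remains to take the supremum over $g_1,\ldots,g_n$.
\end{proof}

\section{Weights and cotype}\label{sect:weights}

This section contains the construction of our spaces. We integrate the norms $\norm\cdot_t$ over all scales, so that the change of scale in Proposition~\ref{prop:scales} becomes a numerical factor.

\begin{definition}\label{def:Y}
A weight is a non-decreasing function $w:(0,\infty)\to(0,\infty)$ with $\int_0^\infty\min\{1,t\}\,w(t)\,t^{-2}\,\mathrm dt<\infty$. For $\mu\in\mathcal V(M)$ and $s\geq0$ we then put
\begin{equation*}
\norm\mu_w:=\int_0^\infty\norm\mu_t\,w(t)\,\frac{\mathrm dt}{t^2}\quad\text{and}\quad\omega_w(s):=\int_0^\infty\min\{s,2t\}\,w(t)\,\frac{\mathrm dt}{t^2}.
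\end{equation*}
Let $Y_w(M)$ be the completion of $\mathcal V(M)$ under the norm $\norm\cdot_w$. Define $\iota:M\to Y_w(M)$ by $\iota(x):=\delta_x-\delta_o$.
\end{definition}

From~(\ref{eq:dipole}) we get
\begin{equation}\label{eq:iota}
\norm{\iota(x)-\iota(y)}_w=\omega_w(d(x,y)).
\end{equation}
The function $\omega_w$ is non-decreasing and positive on $(0,\infty)$. By dominated convergence it tends to zero at zero. Thus $\iota$ is always a uniform embedding. As its image has dense span, $Y_w(M)$ is separable when $M$ is. The following bound does not depend on~$M$.

\begin{theorem}\label{thm:cotype}
Let $0<\alpha<1$ and $c>0$. Assume that the weight $w$ satisfies
\begin{equation}\label{eq:weight}
w(ut)\geq c\cdot u^\alpha\cdot w(t)\quad\text{for all $t>0$ and $0<u\leq1$}.
\end{equation}
Then $Y_w(M)$ has cotype $q:=2/(1-\alpha)$ with constant $\se/c$.
\end{theorem}
\begin{proof}
For $0<\lambda\leq1$, the substitution $t=s\sqrt\lambda$ and~(\ref{eq:weight}) yield
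\begin{equation*}
\int_0^\infty\norm\mu_{t/\sqrt\lambda}\,w(t)\,\frac{\mathrm dt}{t^2}=\frac1{\sqrt\lambda}\int_0^\infty\norm\mu_s\,w(s\sqrt\lambda)\,\frac{\mathrm ds}{s^2}\geq c\cdot\lambda^{-1/q}\cdot\norm\mu_w.
\end{equation*}
If we integrate the inequality from Proposition~\ref{prop:scales} against $w(t)\,t^{-2}\,\mathrm dt$, we thus obtain
\begin{equation*}
c\cdot\sum_{j=1}^n\lambda_j^{1-1/q}\norm{\mu_j}_w\leq\se\cdot\E\norm{\sum_{j=1}^n\varepsilon_j\mu_j}_w.
\end{equation*}
We may assume that all $\mu_j$ are non-zero. Choose $\lambda_j:=\norm{\mu_j}_w^q/S$ with $S:=\sum_j\norm{\mu_j}_w^q$. The left side is then equal to $c\cdot S^{1/q}$. This establishes~(\ref{eq:cotype}) on $\mathcal V(M)$, and by continuity on the completion.
\end{proof}

We will need two choices of weight.

\begin{definition}
For $0<\alpha<1$ and $c_\alpha:=2^{\alpha-1}\alpha(1-\alpha)$, we set
\begin{equation*}
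w_\alpha(t):=c_\alpha t^\alpha\quad\text{and}\quad w_*(t):=\left(1+\max\left\{0,\log\frac1t\right\}\right)^{-2}.
\end{equation*}
We also put $Y_\alpha:=Y_{w_\alpha}(C[0,1])$ and $Z:=Y_{w_*}(C[0,1])$.
\end{definition}

Both functions are indeed weights. Recall that $C[0,1]$ contains an isometric copy of every separable metric space, by the theorem of Banach and Mazur.

\begin{proof}[Proof of (a)$\Rightarrow$(b) in Theorem~\ref{thm:snowflake}]
The weight $w_\alpha$ satisfies~(\ref{eq:weight}) with $c=1$. So $Y_{w_\alpha}(M)$ has cotype $2/(1-\alpha)$ with constant $\se$. Condition~(a) says that $q$ is at least this number, and the left side of~(\ref{eq:cotype}) is non-increasing in~$q$. Splitting the integral at $t=s/2$, we compute
\begin{equation*}
\omega_{w_\alpha}(s)=2c_\alpha\cdot\left(\frac s2\right)^\alpha\cdot\left(\frac1\alpha+\frac1{1-\alpha}\right)=s^\alpha.
\end{equation*}
Now (\ref{eq:iota}) yields the claim.
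\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $0<\alpha<1$. For $0<u\leq1$ we have
\begin{equation*}
1+\log\frac1u\leq\frac2\alpha\left(1+\frac\alpha2\log\frac1u\right)\leq\frac2\alpha\cdot u^{-\alpha/2}.
\end{equation*}
Together with $w_*(ut)\geq w_*(u)w_*(t)$, this shows that $w_*$ satisfies~(\ref{eq:weight}) with $c=\alpha^2/4$. As $\alpha$ was arbitrary, $Z$ has cotype~$q$ for every $q>2$. For $s\geq2$ we have
\begin{equation*}
\omega_{w_*}(s)\geq\int_1^{s/2}\frac{2\,\mathrm dt}t=2\log\frac s2.
\end{equation*}
Hence the uniform embedding $\iota:C[0,1]\to Z$ is coarse as well.
\end{proof}

To conclude this section, we identify the spaces $Y_{w_\alpha}(M)$. Let $H^\alpha(M)$ be the Banach space of $\alpha$-H\"older functions $f:M\to\mathbb R$ with $f(o)=0$. Its norm is the least constant $C$ with $|f(x)-f(y)|\leq C\,d(x,y)^\alpha$ for all $x,y$. The Lipschitz-free space $\mathcal F(M,d^\alpha)$ is the completion of $\mathcal V(M)$ under
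\begin{equation*}
\norm\mu_{\mathcal F}:=\sup\{\mu(f)\,|\,f\in H^\alpha(M)\text{ with }\norm f\leq1\},
\end{equation*}
and its dual is $H^\alpha(M)$. The next proof uses the standard decomposition of a H\"older function into Lipschitz pieces.

\begin{proposition}\label{prop:free}
We have $\norm\mu_{w_\alpha}\leq\norm\mu_{\mathcal F}\leq(8/c_\alpha)\cdot\norm\mu_{w_\alpha}$. In particular, $\mathcal F(M,d^\alpha)$ and $H^\alpha(M)^*$ have cotype $2/(1-\alpha)$, for every metric space~$M$.
\end{proposition}
\begin{proof}
If $y^*$ is a functional of norm at most one on $Y_{w_\alpha}(M)$, then $f:=y^*\circ\iota$ lies in the unit ball of $H^\alpha(M)$ and satisfies $\mu(f)=y^*(\mu)$. This gives the first inequality. For the second, let $f$ be any element of that ball. For $k\in\mathbb Z$ we set
\begin{equation*}
L_k:=2^{k(\alpha-1)}\quad\text{and}\quad f_k(x):=\inf_{y\in M}\left(f(y)+L_k\,d(x,y)\right).
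\end{equation*}
As $s^\alpha-L_ks\leq2^{k\alpha}$ holds for all $s\geq0$, we have $f-2^{k\alpha}\leq f_k\leq f$. Also, $f_k$ is $L_k$-Lipschitz. So $f_k-f_{k+1}$ is $2L_k$-Lipschitz and bounded by $2L_k\cdot2^k$, which yields
\begin{equation*}
\mu(f_k)-\mu(f_{k+1})\leq2L_k\norm\mu_{2^k}\leq8\int_{2^k}^{2^{k+1}}\norm\mu_t\,t^{\alpha-2}\,\mathrm dt.
\end{equation*}
For $k\to-\infty$ we have $\mu(f_k)\to\mu(f)$. For $k\to\infty$ we have $L_k\to0$ and hence $\mu(f_k)\to0$, because $\mu$ has total mass zero. Summation over $k$ gives the second inequality. The final claim follows from Theorem~\ref{thm:cotype}, since cotype passes to the bidual by local reflexivity.
\end{proof}

\section{Bounds on distortion and expansion}\label{sect:lower}

We first show that the exponent in Theorem~\ref{thm:snowflake} is optimal. The argument is a Gaussian version of the smoothing and approximation scheme from~\cite{GMN11,MN08}.

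\begin{proposition}\label{prop:lower}
Assume that $Y$ has cotype~$q$ with constant~$C$, that $0<\alpha<1$, and that $f:\ell_\infty^n\to Y$ satisfies
\begin{equation*}
\norm{x-y}_\infty^\alpha\leq\norm{f(x)-f(y)}\leq D\cdot\norm{x-y}_\infty^\alpha.
\end{equation*}
For $\beta:=1/q-(1-\alpha)/2$ we then have
\begin{equation*}
n^\beta\leq2CD\cdot(4D)^{(1-\alpha)/\alpha}\cdot(2\log(2n))^{(1-\alpha)/2}.
\end{equation*}
\end{proposition}
\begin{proof}
Let $G$ be a standard Gaussian vector in $\mathbb R^n$, and put $g(x):=\E f(x+G)$. The usual bound $\E\norm G_\infty\leq\sqrt{2\log(2n)}$ and Jensen's inequality give
\begin{equation}\label{eq:approx}
\norm{f(x)-g(x)}\leq D\cdot(2\log(2n))^{\alpha/2}=:\eta.
\end{equation}
By differentiating the Gaussian density under the integral, we see that $g$ is continuously differentiable with
\begin{equation*}
\sum_{j=1}^nu_j\,\partial_jg(x)=\E\left(\langle G,u\rangle f(x+G)\right)\quad\text{for }u\in\mathbb R^n.
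\end{equation*}
Fix $u\in\{-1,1\}^n$ and write $G=\xi u/\sqrt n+G'$. Here $\xi:=\langle G,u\rangle/\sqrt n$ is a standard Gaussian variable that is independent of~$G'$. In view of $\E(\xi f(x+G'))=0$, we get
\begin{align*}
\norm{\sum_{j=1}^nu_j\,\partial_jg(x)}&=\sqrt n\cdot\norm{\E\left(\xi\cdot\left(f\left(x+G'+\frac{\xi u}{\sqrt n}\right)-f(x+G')\right)\right)}\\
&\leq D\cdot n^{(1-\alpha)/2}\cdot\E|\xi|^{1+\alpha}\leq D\cdot n^{(1-\alpha)/2}.
\end{align*}
Now (\ref{eq:cotype}) and H\"older's inequality yield
\begin{equation}\label{eq:partials}
\frac1n\sum_{j=1}^n\norm{\partial_jg(x)}\leq CD\cdot n^{-\beta}\quad\text{for all }x\in\mathbb R^n.
\end{equation}
Let $s>0$ be given by $s^\alpha=4\eta$. By~(\ref{eq:partials}) there is a $j$ such that the mean of $\norm{\partial_jg}$ over the cube $[0,s]^n$ is at most $CDn^{-\beta}$. By Fubini's theorem, the same bound holds for its mean over some segment from a point $x$ to $x+se_j$. Together with~(\ref{eq:approx}) we obtain
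\begin{equation*}
s^\alpha\leq\norm{f(x+se_j)-f(x)}\leq s\cdot CD\cdot n^{-\beta}+2\eta.
\end{equation*}
Since $2\eta=s^\alpha/2$, this amounts to $n^\beta\leq2CD\cdot s^{1-\alpha}$, which is the claim.
\end{proof}

\begin{proof}[Proof of the remaining implications in Theorem~\ref{thm:snowflake}]
Clearly (b) implies~(c). Given~(c), we can apply the proposition for all $n$ with the same $C$ and~$D$. This forces $\beta\leq0$, which is~(a).
\end{proof}

Next, we derive the lower bound on the scaling parameter in the metric cotype inequality.

\begin{corollary}\label{cor:metric-cotype}
For $q>2$ and $\alpha:=1-2/q$, the space $Y_\alpha$ has cotype~$q$. If (\ref{eq:metric-cotype}) holds for all $f:\mathbb Z_m^n\to Y_\alpha$, then we have
\begin{equation*}
m\geq2^{1-q/2}\cdot\Gamma^{-q/2}\cdot\sqrt n.
\end{equation*}
In particular, no fixed $\Gamma$ allows for $m=O(n^{1/q})$.
\end{corollary}
\begin{proof}
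Equip $\mathbb Z_m^n$ with the maximum $d$ of the cyclic distances in the coordinates. We have a map $f:\mathbb Z_m^n\to Y_\alpha$ with $\norm{f(x)-f(y)}=d(x,y)^\alpha$. As $\alpha q=q-2$, the left side of~(\ref{eq:metric-cotype}) equals $n\cdot(m/2)^{q-2}$. The right side is at most $\Gamma^qm^q$.
\end{proof}

The consequence for expanders is equally direct.

\begin{corollary}\label{cor:expanders}
Consider a connected graph with $N\geq2$ vertices and degrees at most $\Delta\geq2$, and put $r:=\lfloor\log_\Delta(N/2)\rfloor$. If (\ref{eq:Poincare}) holds for all maps into $Y_w(C[0,1])$, then we have
\begin{equation*}
\gamma\geq\frac12\cdot\left(\frac{\omega_w(r)}{\omega_w(1)}\right)^2.
\end{equation*}
Hence there are no expanders with respect to $Z$ or to any of the spaces~$Y_\alpha$.
\end{corollary}
\begin{proof}
Embed the graph with its path metric isometrically into $C[0,1]$, and compose with~$\iota$. By~(\ref{eq:iota}), the right side of~(\ref{eq:Poincare}) equals $\gamma\cdot\omega_w(1)^2$. At most $\Delta^r\leq N/2$ vertices have distance less than $r$ from a given one. So the left side is at least $\omega_w(r)^2/2$. Finally, $\omega_{w_*}$ and $\omega_{w_\alpha}$ are unbounded.
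\end{proof}

\section{Cotype and almost additive maps}\label{sect:K-spaces}

The $\mathcal K$-space property asks for the same kind of passage as in~\cite{Bruck81,FK21}, from an estimate for two summands to one for arbitrarily many. In both settings, non-trivial type makes this passage possible. We now show that finite cotype of the dual does not.

\begin{theorem}\label{thm:K-space}
For $0<\alpha<1$, the space $X:=H^\alpha(c_0)$ is not a $\mathcal K$-space, even though $X^*$ has cotype $2/(1-\alpha)$.
\end{theorem}

The claim about $X^*$ is part of Proposition~\ref{prop:free}. For the other claim, we use the following uniformity principle~\cite[Proposition~3.3]{Kalton78}: if $X$ is a $\mathcal K$-space, then there is a number $\kappa$ such that each quasi-linear $F$ with constant $Q$ admits a linear $L$ with $|F(x)-L(x)|\leq\kappa Q\norm x$. We will violate this principle with maps that come from the Hahn--Banach theorem. Write $B$ for the closed unit ball of~$X$.

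\begin{definition}\label{def:p}
Given an integer $R\geq1$, put $W:=R^\alpha$ and $n:=2\cdot4^R$. Define $x_1,\ldots,x_n,\bar x\in B$ by
\begin{equation*}
x_i(u):=\frac{\min\{|u_i|,R\}}{R^{1-\alpha}}\quad\text{for }u\in c_0,\qquad\bar x:=\frac1n\sum_{i=1}^nx_i.
\end{equation*}
Let $\mathcal E$ be the real vector space that is generated by symbols $[a]$ for $a\in B$, subject only to $[-a]=-[a]$. By a relation we mean an element $[a_1]+[a_2]+[a_3]+[a_4]$ with $a_1+a_2+a_3+a_4=0$. For $y\in\mathcal E$ we set
\begin{equation*}
p(y):=\inf\left\{\left.\sum_rc_r+W\sum_sd_s\,\right|\,y=\sum_rc_r\rho_r+\sum_sd_s[b_s]\right\},
\end{equation*}
where the sums are finite, the $\rho_r$ are relations, and we have $b_s\in B$ and $c_r,d_s\geq0$. Finally, put $z:=\sum_{i=1}^n[x_i]-n[\bar x]$.
\end{definition}

Note that $p$ is a seminorm, as the negative of a relation is a relation. To bound $p(z)$ from below, we read a representation of $z$ as a graph and map this graph into~$c_0$.

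\begin{lemma}\label{lem:graph}
We have $p(z)\geq n\cdot(W-2)/4$.
\end{lemma}
\begin{proof}
We obtain a basis of $\mathcal E$ by choosing one symbol from each pair $[a],[-a]$ with $a\neq0$. In this basis, $z$ and all $\rho_r$ and $[b_s]$ have integer coordinates. For fixed $\rho_r$ and $b_s$, the admissible coefficients thus form a rational polyhedron, in which the rational points are dense. After clearing denominators and repeating terms, it suffices to consider an equation
\begin{equation}\label{eq:representation}
\sum_{r=1}^k\rho_r+\sum_{s=1}^l[b_s]+N\sum_{i=1}^n[-x_i]+nN[\bar x]=0
\end{equation}
with an integer $N\geq1$, and to show $k+Wl\geq nN(W-2)/4$.

We build a graph whose vertices carry elements of~$B$. For each $\rho_r$ there is a vertex that carries its four elements, and for each $s$ there is a vertex that carries~$b_s$. For each $i$ there are $N$ vertices that carry $-x_i$, called sources of type~$i$. There are also $nN$ vertices that carry~$\bar x$, called sinks. By~(\ref{eq:representation}), each $a\neq0$ is carried exactly as often as~$-a$. Match the occurrences of $a$ with those of $-a$, and draw an edge for each matched pair. Loops and multiple edges are allowed. All degrees are at most four, and there are at most $2k+l/2+nN$ edges.

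For a vertex~$v$, let $d_i(v)\in[0,\infty]$ be its graph distance from the set of sources of type~$i$. Define $u(v)\in c_0$ by $u(v)_i:=\max\{0,R-d_i(v)\}$ for $i\leq n$ and $u(v)_i:=0$ for $i>n$. Consider
\begin{equation*}
S:=\sum_v\ \sum_{a\text{ carried by }v}a(u(v)).
\end{equation*}
If $v$ and $v'$ are adjacent, then we have $\norm{u(v)-u(v')}\leq1$, so that $|a(u(v))-a(u(v'))|\leq1$ holds for all $a\in B$. By grouping the summands along the edges, we get
\begin{equation*}
S\geq-\left(2k+\frac l2+nN\right).
\end{equation*}
Now group them by vertices. A vertex that belongs to a relation contributes zero. The one that carries $b_s$ contributes at most $\norm{u(v)}^\alpha\leq W$. Each source contributes exactly~$-W$. Fewer than $4^R$ vertices have distance less than $R$ from a given sink~$v$. So at most $4^R=n/2$ coordinates of $u(v)$ are non-zero, and the sink contributes at most $W/2$. Altogether we have
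\begin{equation*}
S\leq lW-\frac{nNW}2.
\end{equation*}
The two bounds on $S$ yield $2k+l(W+1/2)\geq nN(W-2)/2$. In view of $W\geq1$, the left side is at most $2(k+Wl)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K-space}]
Choose a linear functional $\Phi$ on $\mathcal E$ with $|\Phi|\leq p$ and $\Phi(z)=p(z)$. The function $\phi(a):=\Phi([a])$ on $B$ is odd and bounded by~$W$. It satisfies
\begin{equation}\label{eq:four}
|\phi(a_1)+\phi(a_2)+\phi(a_3)+\phi(a_4)|\leq1\quad\text{when }a_1+a_2+a_3+a_4=0.
\end{equation}
For a unit vector $a$ and $s\in[0,1]$, put $\psi(s):=\phi(sa)-s\phi(a)$. This function is bounded and vanishes at $0$ and~$1$. From~(\ref{eq:four}) we get
\begin{equation*}
\left|\psi(s)+\psi(s')-2\psi\left(\frac{s+s'}2\right)\right|\leq1.
\end{equation*}
Each point of $[0,1]$ is the midpoint of an endpoint and some point of $[0,1]$. Hence we have $2\sup|\psi|\leq1+\sup|\psi|$, that is, $|\psi|\leq1$.

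Set $F(x):=\norm x\cdot\phi(x/\norm x)$ and $F(0):=0$. Then $F$ is homogeneous, and we have just seen that $|F-\phi|\leq1$ holds on~$B$. For $\norm x+\norm y=1$ we apply~(\ref{eq:four}) to $x,y,-(x+y)$ and $0$, which gives $|F(x+y)-F(x)-F(y)|\leq4$. By homogeneity, $F$ is quasi-linear with constant~$4$.

Now assume that $L$ is linear with $|F(x)-L(x)|\leq K\norm x$. Then $|\phi-L|\leq K+1$ holds on~$B$. Using $\sum L(x_i)=nL(\bar x)$ and Lemma~\ref{lem:graph}, we obtain
\begin{equation*}
n\cdot\frac{R^\alpha-2}4\leq\Phi(z)=\sum_{i=1}^n\phi(x_i)-n\phi(\bar x)\leq2n(K+1).
\end{equation*}
As $R$ is arbitrary, the uniformity principle fails for~$X$.
\end{proof}

It is no accident that this counterexample has a dual without expanders. We end with a converse, which extends the use of concentrators by Kalton and Roberts~\cite{KR83}. Call a map on the vertices of a graph $1$-Lipschitz if its values at adjacent vertices have distance at most one.

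\begin{proposition}\label{prop:converse}
Let $X$ be a Banach space. Assume that there are numbers $\Delta,C$ and arbitrarily large finite connected graphs $(V,E)$ with degrees at most~$\Delta$, such that every $1$-Lipschitz map $\varphi:V\to X^*$ admits an $x^*\in X^*$ with
\begin{equation}\label{eq:concentration}
\frac1{|V|}\sum_{v\in V}\norm{\varphi(v)-x^*}\leq C.
\end{equation}
Then $X$ is a $\mathcal K$-space.
\end{proposition}
\begin{proof}
Let $F$ be quasi-linear with constant~$1$, and put $K:=2\Delta(2C+1)$. We first show
\begin{equation}\label{eq:many-terms}
\left|\sum_{i=1}^kF(y_i)\right|\leq K\cdot\sum_{i=1}^k\norm{y_i}\quad\text{when }\sum_{i=1}^ky_i=0.
\end{equation}
We may assume $y_i\neq0$ and $\sum\norm{y_i}=1$. Take one of the graphs with $N\geq2k$ vertices. The numbers $N_i:=\lceil N\norm{y_i}/2\rceil$ have sum at most~$N$. For each $i$, put $x_v:=y_i/N_i$ on $N_i$ vertices, using disjoint sets of vertices for different~$i$. Put $x_v:=0$ elsewhere. We then have $\norm{x_v}\leq2/N$ and $\sum x_v=0$ and $\sum F(x_v)=\sum F(y_i)$.

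Orient the edges. For a family $(b_e)\in\ell_1(E;X)$, let $(\partial b)_v:=\sum_{e\ni v}\pm b_e$, with the sign determined by the orientation. Since the graph is connected, $\partial$ maps onto the space of families with sum zero. For the quotient norm on this space, the functionals of norm at most one are given by the $1$-Lipschitz maps $\varphi:V\to X^*$. By~(\ref{eq:concentration}) these satisfy
\begin{equation*}
\sum_v\varphi(v)(x_v)=\sum_v(\varphi(v)-x^*)(x_v)\leq2C.
\end{equation*}
So we find $(b_e)$ with $(\partial b)_v=x_v$ for all $v$ and $\sum\norm{b_e}\leq2C+1$. At each vertex, repeated use of quasi-linearity gives
\begin{equation*}
\left|F(x_v)-\sum_{e\ni v}\pm F(b_e)\right|\leq\Delta\cdot\sum_{e\ni v}\norm{b_e}.
\end{equation*}
When we sum over the vertices, the terms $\pm F(b_e)$ cancel, and (\ref{eq:many-terms}) follows.

Now let $\pi(x)$ be the infimum of $\sum_i(F(y_i)+K\norm{y_i})$ over all finite decompositions $x=\sum_iy_i$. By~(\ref{eq:many-terms}) we have $\pi(x)\geq F(x)-K\norm x$, so that $\pi$ is a finite sublinear functional. The Hahn--Banach theorem provides a linear $L$ with $L(x)\leq\pi(x)\leq F(x)+K\norm x$. Applying this to $x$ and $-x$, we get $|F(x)-L(x)|\leq K\norm x$.
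\end{proof}

\begin{corollary}
If the unit ball of $X^*$ embeds uniformly into a Hilbert space, then $X$ is a $\mathcal K$-space. In particular, every $C^*$-algebra is a $\mathcal K$-space.
\end{corollary}
\begin{proof}
Under the given assumption, classical expanders satisfy~(\ref{eq:concentration}). This is due to Ozawa~\cite[Appendix~A]{Ozawa04}, and we recall the reason. Given a $1$-Lipschitz map~$\varphi$, let $r$ be minimal such that some closed ball of radius $r$ around a point $\varphi(v_0)$ contains $\varphi(v)$ for more than half of the vertices. By expansion, the proportion of vertices at distance more than $k$ from this majority decays exponentially in~$k$. Hence the mean of $\norm{\varphi(v)-\varphi(v_0)}$ is at most $r$ plus a constant, and it suffices to bound~$r$.

Let $\chi(v)$ be the radial retraction of $(\varphi(v)-\varphi(v_0))/(2r)$ onto the unit ball. Along edges, $\chi$ changes by at most $1/r$. Compose $\chi$ with the uniform embedding and apply~(\ref{eq:Poincare}) in Hilbert space. If $r$ exceeds a bound that depends only on the embedding and the expansion, we find a set $A$ of more than half of the vertices such that $\chi(A)$ has diameter less than~$1/4$. Some $v\in A$ has $\norm{\chi(v)}\leq1/2$, so the retraction has no effect on~$A$. But then $\varphi(A)$ has diameter less than $r/2$, against the choice of~$r$.

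Finally, the dual of a $C^*$-algebra is the $L^1$-space of a von Neumann algebra. The noncommutative Mazur map from its unit ball to that of the corresponding $L^2$-space is H\"older continuous with Lipschitz inverse~\cite{Ricard15}.
\end{proof}

\noindent
{\bf Final Comment:} Two questions are not settled here. We do not know whether a coarsely universal space can have cotype exactly~$2$, although Theorem~\ref{thm:snowflake} rules out snowflake embeddings in this case. Also, a gap remains between the lower bound of order $n^{1/2}$ in Corollary~\ref{cor:metric-cotype} and the upper bound of order $n^{1+1/q}$ from~\cite{GMN11}.

\end{document}
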